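\documentclass{llncs}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\vc}{\mathit{vc}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\col}{\mathit{col}}
\newcommand{\grl}{g_{rl}}
\newcommand{\q}{\mathbf{q}}

\title{The Smallest Grammar Is NP-Hard to Approximate\\ within Any Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We prove that, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm
approximates the smallest grammar of a text within a constant factor. The
question has been open since 2002, when ratios below $8569/8568$ were ruled
out. Let $g(T)$ be the least size of a context-free grammar that generates only
the text $T$, and let $\grl(T)\le g(T)$ be the least size when run-length rules
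are allowed. For every constant $C$, we show that it is NP-hard to distinguish
$g(T)\le K$ from $\grl(T)>CK$, even if $T$ is binary. The proof uses the primary
occurrences of grammar-compressed indexes to bound the size of a grammar from
below.
\end{abstract}

\section{Introduction and Related Work}

A grammar-based compressor stores a text $T[1..u]$ as a context-free grammar
that derives $T$ and nothing else. The {\em size} of the grammar is the total
length of its right-hand sides, and $g(T)$ denotes the least possible size. A
{\em run-length} grammar \cite{NIIBT16} may also have rules $X\rightarrow Y^e$,
each of size 2, and its least size is $\grl(T)\le g(T)$. The space of a
grammar-compressed index is governed by the size of the grammar it receives, so
one would like to come close to these optima in polynomial time.

Rytter \cite{Ryt03} and Charikar et al.~\cite{CLLPPSS05} achieved the
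approximation ratio $O(\lg(u/g(T)))$, and simpler algorithms with logarithmic
ratio followed \cite{Sak05,Jez15}. The usual analysis compares the output with
the LZ77 parse of $T$. That comparison cannot be improved, as Bille et
al.~\cite{BGJLTZ26} recently showed that $g(T)$ can exceed the number of
phrases by a factor $\Omega(\lg u)$, even when phrases do not overlap their
sources. Their result does not exclude better algorithms.

The known hardness results are far from these ratios. Computing $g(T)$ is
NP-hard \cite{SS82}, also on fixed alphabets \cite{CFGGS21} and, by a recent
result of Chen \cite{Che26}, on binary texts. Computing $\grl(T)$ is NP-hard
too \cite{KIKB24}. Lehman and Shelat \cite{LS02,CLLPPSS05} excluded ratios below
$8569/8568$ by a reduction from vertex cover. They also showed that a ratio
$o(\lg u/\lg\lg u)$ would improve on Yao's method for addition chains
\cite{Yao76}. This is a barrier rather than a hardness proof, and it says nothing
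about run-length grammars. Whether some constant ratio can be achieved has
remained open; Shibata and Bannai \cite{SB26} give a recent account.

The reduction from vertex cover yields a small gap because a violated
constraint can be repaired with a constant number of extra symbols. For a large
gap we need strings that are cheap if {\em any one} of many shared pieces has
been built, and very expensive otherwise.

Our strings have an asymmetry resembling one in the index of Claude and Navarro
\cite{CN12}, where prefixes and suffixes are much easier to extract than
arbitrary substrings: their index expands them along the leftmost and rightmost
paths of the grammar, extending work of Gasieniec et al.~\cite{GKPS05}. An
idea of their index that we use in the lower bound, which goes back to K\"arkk\"ainen \cite{Kar99}, is that every occurrence
of a string descends from a {\em primary} one, which crosses a boundary between
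the symbols of a rule. We design a text in which prefixes and suffixes are
nearly free but never suffice, and we charge each rule for a single primary
occurrence. This settles the question.

\begin{theorem} \label{thm:main}
For every constant $C\ge 1$, given a binary text $T$ and an integer $K$, it is
NP-hard to distinguish $g(T)\le K$ from $\grl(T)>CK$. Hence, unless
$\mathrm{P}=\mathrm{NP}$, neither the smallest grammar nor the smallest
run-length grammar can be approximated within a constant factor in polynomial
time.
\end{theorem}

The remaining sections describe the reduction. We start from vertex cover in
hypergraphs and transform the instance so that its hyperedges become paths with
a tree-like ordering. Each vertex then becomes an interval of a string, chosen so
that it is expensive to assemble. Each path becomes a sequence of overlapping
strings, which can be generated cheaply once one of its intervals is available.
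Finally we show that every grammar must assemble one interval per path. The
proof relies on two published results, stated in Sections~\ref{sec:hyper}
and~\ref{sec:intervals}.

\section{Basic Concepts}

\subsection{Grammars and Primary Occurrences}
\label{sec:grammars}

We write $\F(X)$ for the string generated by a symbol $X$. In lower bounds we
put the grammar in binary form. Unused rules are dropped, rules with one symbol
are substituted away, and a rule with $k\ge 2$ symbols is split into $k-1$ rules
with two symbols. A rule $X\rightarrow Y^e$ is replaced by the rules
$Y^j\rightarrow Y^{j-1}Y$, for $2\le j\le e$. This last step may create many
rules, which we account for in Section~\ref{sec:runs}.

The {\em junction} of a rule $X\rightarrow YY'$ is the boundary between $\F(Y)$
and $\F(Y')$ in $\F(X)$. An occurrence of a string in $\F(X)$ is {\em primary}
for the rule if it has positions on both sides of the junction.

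\subsection{Covering Hypergraphs}
\label{sec:hyper}

A {\em cover} of a hypergraph $H$ is a set of vertices that meets every
hyperedge, and $\vc(H)$ is the least size of a cover. The {\em rank} of $H$ is
the largest size of a hyperedge, and its {\em degree} is the largest number of
hyperedges containing one vertex. We need a gap for hypergraphs where both are
bounded. For completeness we recall the argument, due to Lund and Yannakakis
\cite{LY94}.

A {\em label cover} instance is a bipartite graph with sides $V_1,V_2$, two
alphabets $\Sigma_1,\Sigma_2$, and a map $\pi_{xy}:\Sigma_1\rightarrow\Sigma_2$
for each edge $(x,y)$. A labeling satisfies the edge if $\pi_{xy}$ sends the
label of $x$ to that of $y$. For every $\epsilon>0$ it is NP-hard to distinguish
instances where all the edges can be satisfied from those where at most a
fraction $\epsilon$ can, even if the graph is biregular and its degrees and
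alphabet sizes are bounded by a function of $\epsilon$
\cite{ALMSS98,Raz98,Fei98}. We may assume the graph is regular: replace each
vertex by as many copies as its degree, and join all the copies of adjacent
vertices. This preserves the best fraction of satisfied edges.

Let $K=|V_1|+|V_2|$. The vertices of $H$ are the pairs formed by a vertex of the
graph and a label for it. For each edge $(x,y)$ and each $D\subseteq\Sigma_2$ we
create the hyperedge
\[
\{(x,a): \pi_{xy}(a)\in D\}\;\cup\;\{(y,b): b\notin D\}.
\]
A labeling that satisfies all the edges is a cover of size $K$. Conversely, a
cover of size at most $CK$ gives each vertex $v$ of the graph a list $D_v$ of
labels. Taking $D=D_y$ shows that $\pi_{xy}(D_x)$ meets $D_y$ for every edge. By
regularity, at least half of the edges have $|D_x|+|D_y|\le 4C$. Random labels
from the lists thus satisfy an expected fraction at least $1/(8C^2)$. Choosing
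$\epsilon$ below this value gives the following.

\begin{lemma} \label{lem:hyper}
For every $C\ge1$ there are constants $r$ and $\Delta$ such that it is NP-hard to
distinguish $\vc(H)\le K$ from $\vc(H)>CK$, for hypergraphs $H$ of rank at most
$r$ and degree at most $\Delta$ without isolated vertices.
\end{lemma}

\subsection{Computing Sets of Intervals}
\label{sec:intervals}

A {\em scheme} on $[1..\ell]$ is a family of intervals of length at least 2, each
of which is the disjoint union of two intervals that are singletons or members
of the family. It {\em computes} its members and the singletons. For a set $\I$ of
intervals, $\cost(\I)$ is the least size of a scheme that computes all of them.
Clearly $\cost(\I\cup\J)\le\cost(\I)+\cost(\J)$.

Chazelle and Rosenberg \cite{CR91} proved that there are sets of $n$ intervals
in an array of length $n$ whose sums require $\Omega(n\,\alpha(n))$ semigroup
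additions, where $\alpha$ is the inverse Ackermann function. A scheme is a way
of computing those sums. Thus, for every $\rho_0$, some set of at most $n$
intervals of some $[1..n]$ has cost at least $(\rho_0+1)n$. Shibata et
al.~\cite{SNYI25} have used the hardness of such range sums to separate grammars
from a variant of LZ77. We need a set whose subsets are all expensive.

To {\em reduce} a set $\J$ of intervals of $[1..\ell]$, delete the positions that
precede or follow all of them, and fuse consecutive positions that no endpoint
separates. Fewer than $2|\J|$ positions remain. The cost drops by at most $\ell$,
since the fused pieces can be computed with at most $\ell$ intervals. Reducing
the set above thus gives a set of cost at least $\rho_0 n$.

Among the finitely many nonempty reduced sets with at most $n$ intervals, let
$\I$ maximize $\rho=\cost(\I)/|\I|$, so that $\rho\ge\rho_0$. Let $m=|\I|$. For
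any $\J\subseteq\I$, reducing $\I\setminus\J$ shows that
$\cost(\I\setminus\J)\le\rho(m-|\J|)+2m$. Subtracting this from
$\cost(\I)=\rho m$ bounds $\cost(\J)$ from below.

\begin{lemma} \label{lem:intervals}
For every $\rho_0$ there are $\rho\ge\rho_0$ and a set $\I$ of $m$ intervals of
$[1..\ell]$, with $\ell\le 2m$, such that $\cost(\I)=\rho m$ and
$\cost(\J)\ge\rho|\J|-2m$ for all $\J\subseteq\I$.
\end{lemma}

\section{Preprocessing the Hypergraph}
\label{sec:preproc}

The text we build in Section~\ref{sec:text} is defined recursively, and the
recursion terminates only for covering instances of a special form. We call two
strings {\em incomparable} if neither is a prefix of the other.

\begin{definition} \label{def:system}
A {\em path system} $\Sys$ is a directed graph together with a set of directed
paths, called {\em demands}. Each node $z$ has a label $\tau(z)$, which is a string
of length $j(z)\in[1..d]$ over an ordered alphabet $\Omega$. We require that
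\begin{enumerate}
\item for every arc $z\rightarrow z'$, $\tau(z)$ is a proper prefix of $\tau(z')$;
\item distinct out-neighbors of a node have incomparable labels.
\end{enumerate}
A {\em cover} is a set of nodes that meets every demand, and $\vc(\Sys)$ is the
least size of a cover. We write $|\Sys|$ for the number of nodes and arcs plus
the total number of nodes in the demands.
\end{definition}

Let $H=(V,\mathcal{E})$ be as in Lemma~\ref{lem:hyper}. We turn it into a path
system by making many copies of each vertex. The label of a node records the
choices made earlier on its path, and we must keep a cover from exploiting this
record. We do so by encoding each choice as the difference of two digits, one
known to the earlier nodes and one to the later nodes. Pach and Tardos
\cite{PT13} used a similar device, with coinciding digits, in their lower bound
for $\epsilon$-nets.

\subsection{Copying the Vertices}

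Call two distinct vertices {\em neighbors} if they share a hyperedge. We greedily
compute a coloring $\col:V\rightarrow[1..k]$, with $k=(r\Delta)^2+1$, such that
the neighbors of any vertex have distinct colors. Let
$\eta=1/(2^{r+1}\Delta)$. We fix integers $w,\theta,\omega$, in this order, so that
for $d=w^\theta$ we have
\[
r^2/w\le\eta/3,\qquad 2r/\sqrt{\theta}\le\eta/3,\qquad dk/\omega\le\eta/3.
\]

Let $\Omega=\mathbb{Z}_\omega$, ordered arbitrarily. The nodes are the triples
$(v,j,x)\in V\times[1..d]\times\Omega^d$, so each vertex has $M=d\,\omega^d$
copies. The label of $(v,j,x)$ is $x[1..j]$. There is an arc
$(v,j,x)\rightarrow(v',j',x')$ whenever
\begin{itemize}
\item $v$ and $v'$ are neighbors, $j<j'$, and $x'$ agrees with $x$ outside
$[j+1..j']$;
\item $x'[j']-x[j']=\col(v')$, and $x'[i]-x[i]\notin[1..k]$ for all $j<i<j'$.
\end{itemize}
The demands are all the directed paths whose first components list the vertices
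of a hyperedge, once each and in any order.

Condition 1 of Definition~\ref{def:system} is immediate. For condition 2, let
$(v',j',x')$ and $(v'',j'',x'')$ be out-neighbors of $(v,j,x)$, with the first
label a prefix of the second. Then $x''[j']-x[j']=\col(v')\in[1..k]$, which forces
$j''=j'$ and $\col(v'')=\col(v')$. Hence the two nodes are equal.

The copies of a cover of $H$ form a cover of $\Sys$, so
$\vc(\Sys)\le M\cdot\vc(H)$.

\subsection{Recovering a Cover of the Hypergraph}

Fix a cover $U$ of $\Sys$. Let $a_{v,j}(x)$ be $0$ if $(v,j,x)\in U$ and $1$
otherwise. For $J\subseteq[1..d]$, let $A_J$ average a function on $\Omega^d$ over
the coordinates in $J$. We use the $L_2$ norm for the uniform distribution. The
operators $A_J$ are orthogonal projections, and for $J\subseteq J'$ we have
\begin{equation} \label{eq:proj}
\|A_Ja-A_{J'}a\|^2=\|A_Ja\|^2-\|A_{J'}a\|^2.
\end{equation}

For $0\le s\le\theta$, cut $[1..d]$ into consecutive {\em $s$-blocks} of length
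$w^s$. We use the standard energy argument to show that, for most $s$, averaging
over an $(s+1)$-block changes little beyond averaging over an $s$-block. Let
$[\alpha_s..\beta_s]$ be the $s$-block that contains $j$, and write $a=a_{v,j}$.
For $s<\theta$ define
\begin{align*}
\delta_1(v,j,s)&=\|A_{[j+1..\beta_s]}a-A_{[j+1..\beta_{s+1}]}a\|,\\
\delta_2(v,j,s)&=\|A_{[\alpha_s..\beta_{s+1}]}a-A_{[\alpha_{s+1}..\beta_{s+1}]}a\|.
\end{align*}
By (\ref{eq:proj}), the sum of $\delta_1^2$ over $s$ telescopes and is at most 1.
Also by (\ref{eq:proj}),
$\delta_2^2\le\|A_{[\alpha_s..\beta_s]}a\|^2-\|A_{[\alpha_{s+1}..\beta_{s+1}]}a\|^2$,
so the same holds for $\delta_2^2$. Therefore, for each $v$ and $j$, the average
of $\delta_1+\delta_2$ over $s$ is at most $2/\sqrt{\theta}$.

Now choose uniformly at random $s\in[0..\theta-1]$, an $(s+1)$-block $W$, and a
string $y\in\Omega^d$. For each vertex $v$, let
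\[
p_v=\frac{1}{|W|}\sum_{j\in W}(A_Wa_{v,j})(y).
\]
Then $\E[1-p_v]$ is the fraction of the copies of $v$ that lie in $U$. We claim
that every hyperedge $\{v_1,\ldots,v_n\}$ satisfies
\begin{equation} \label{eq:product}
\E\Big[\prod_{i=1}^n p_{v_i}\Big]\le\eta.
\end{equation}

The left side equals $\E[\prod_i(A_Wa_{v_i,j_i})(y)]$, where $j_1,\ldots,j_n$ are
independent and uniform in $W$. Two of them share an $s$-block with probability at
most $r^2/w$. Fix $s$, $W$ and the $j_i$ so that this does not happen, and
renumber so that $j_1<\cdots<j_n$. Write $a_i=a_{v_i,j_i}$, let $J_i$ be the
$s$-block of $j_i$, and let $\beta=\max W$.

Draw $f,t\in\Omega^d$ uniformly and independently, except that
$t[j_i]=f[j_i]+\col(v_i)$ for all $i$. Each string
$x_i=t[1..j_i]\,f[j_i+1..d]$ is uniform. The nodes $(v_i,j_i,x_i)$ form a demand
unless $t$ and $f$ differ by a value in $[1..k]$ at some other coordinate. Since
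$U$ meets every demand,
\[
\E\Big[\prod_i a_i(x_i)\Big]\le dk/\omega.
\]
We replace the factors of this product in two passes. All the factors stay in
$[0,1]$, so replacing one changes the expectation by at most the norm of the
difference.

In the first pass, for $i=1,\ldots,n$, we replace $a_i$ by
$b_i=A_{[j_i+1..\beta]}a_i$. Consider the digits of $f$ in $[j_i+1..\max J_i]$.
They are independent of all the other digits of $f$ and $t$. The earlier factors,
already replaced, do not depend on them, and the later factors read $t$ at those
coordinates. We can thus average $a_i$ over $[j_i+1..\max J_i]$ without changing
the expectation. Passing from there to $b_i$ changes it by at most
$\delta_1(v_i,j_i,s)$. After this pass we may evaluate all the factors at the same
uniform string $y=t[1..\beta]\,f[\beta+1..d]$, because $b_i(x_i)=b_i(y)$.

In the second pass, for $i=n,\ldots,1$, we replace $b_i$ by $A_Wa_i$. No other
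factor depends on the digits of $y$ in $[\min J_i..j_i]$. Averaging over them turns
$b_i$ into $A_{[\min J_i..\beta]}a_i$ without changing the expectation. Passing to
$A_Wa_i$ changes it by at most $\delta_2(v_i,j_i,s)$.

Each $j_i$, in the original numbering, is uniform in $[1..d]$ and independent of
$s$. The left side of (\ref{eq:product}) is therefore at most
$r^2/w+dk/\omega+2r/\sqrt{\theta}\le\eta$, as claimed.

Consider the random set $\{v: p_v<1/2\}$. By Markov's inequality its expected size
is at most $2|U|/M$. By (\ref{eq:product}), it misses a given hyperedge with
probability at most $2^r\eta=1/(2\Delta)$. Adding one vertex for each missed
hyperedge gives a cover of $H$. Since $|\mathcal{E}|\le\Delta\cdot\vc(H)$, we obtain
$\vc(H)\le 2|U|/M+\vc(H)/2$, that is, $|U|\ge M\cdot\vc(H)/4$.

Finally, $|V|\le r\Delta\cdot\vc(H)$, and each node lies on a bounded number of
arcs and demands. We have proved the following.

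\begin{lemma} \label{lem:system}
Let $H$ have rank at most $r$, degree at most $\Delta$, and no isolated vertices.
We can build in polynomial time a path system $\Sys$ with
\[
M\cdot\vc(H)/4\le\vc(\Sys)\le M\cdot\vc(H)
\qquad\textrm{and}\qquad |\Sys|\le B\cdot\vc(\Sys).
\]
The values $M$, $B$, $d$, $|\Omega|$, and the bound on the degrees of $\Sys$ depend
only on $r$ and $\Delta$.
\end{lemma}

\section{Building the Text}
\label{sec:text}

Suppose one string ends with $RO$, another begins with $OR'$, and we have
nonterminals for all their prefixes and suffixes. Then $RO$ and $OR'$ are
available, but they overlap. To generate $ROR'$ we would like to have $R$ or $R'$
alone, and these are neither prefixes nor suffixes. In the same way, a string
$R_1O_1R_2\ldots O_{n-1}R_n$ is easy to generate once we have any one of the $R_i$.
We will encode each demand by such a string. The difficulty is to make all the
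required overlaps hold at once.

Let $\Sys$ come from Lemma~\ref{lem:system}, and let $\I$ come from
Lemma~\ref{lem:intervals} with $\rho_0=22B$. Note that $B$ is fixed before $\I$ is
chosen, and that $\I$ has constant size. We number the intervals
$I_1,\ldots,I_m$ by nonincreasing right endpoint.

\subsection{Lines and Links}

We take one copy of $\Sys$ for each vector $\q=(q_1,\ldots,q_d)\in[1..m]^d$. In copy
$\q$, node $z$ stands for the interval $I_{q_{j(z)}}$ on a {\em line} $L(z,\q)$.
Different nodes have different lines, and $L(z,\q)=L(z,\q')$ exactly when $\q$ and
$\q'$ agree outside coordinate $j(z)$. Each node thus has $m^{d-1}$ lines, and the
pairs $(z,\q)$ correspond one-to-one to the pairs formed by a line and an interval
of $\I$. If $\tau(z)=\tau_1\ldots\tau_j$, the {\em label} of $L(z,\q)$ is
$\tau_1q_1\tau_2\ldots q_{j-1}\tau_j$.

Each arc $z\rightarrow z'$ and each $\q$ define a {\em link} from $L=L(z,\q)$ to
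$L'=L(z',\q)$. The label of $L'$ begins with the label of $L$ followed by
$q_{j(z)}$. A link leaving $L$ is determined by $q_{j(z)}$ and $z'$. By
Definition~\ref{def:system}, the links leaving $L$ therefore lead to lines with
pairwise incomparable labels.

A line is a sequence of {\em items},
\[
L=\gamma_{L,0}\;c_{L,1}\;\gamma_{L,1}\;c_{L,2}\;\ldots\;c_{L,\ell}\;\gamma_{L,\ell}.
\]
Each $c_{L,h}$ is a new terminal, which we call a {\em letter}. Each {\em gap}
$\gamma_{L,h}$ is a possibly empty sequence of items contributed by the links. For
the link $\lambda$ above, let $z$ stand for $[a..b]$ and $z'$ for $[a'..b']$. We put
an {\em exit item} in the gap $\gamma_{L,b}$ and an {\em entry item} in the gap
$\gamma_{L',a'-1}$.

Within a gap, the exit items are sorted by decreasing lexicographic order of the
labels of their destinations, and the entry items follow in any order. By our
numbering of the intervals, the exit items of the whole line are then in
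decreasing order too.

\subsection{Expanding the Items}
\label{sec:expand}

Each link $\lambda$, from $L$ to $L'$, has three new terminals: a {\em marker}
$\#_\lambda$ and two {\em brackets} $\langle_\lambda$ and $\rangle_\lambda$. Let
$P_\lambda$ be the expansion of the items of $L'$ that precede the entry item of
$\lambda$. Let $S_\lambda$ be the expansion of the items of $L$ that follow its exit
item. Then
\[
\textrm{the exit item expands to }\ \langle_\lambda\,P_\lambda\,\#_\lambda,
\qquad
\textrm{the entry item expands to }\ \#_\lambda\,S_\lambda\,\rangle_\lambda.
\]
Hence $P_\lambda\#_\lambda S_\lambda$ is both a suffix of the expansion of $L$ and a
prefix of the expansion of $L'$.

We must check that this recursion terminates. Traverse the trie of the line labels
depth-first, visiting children in increasing order, with a clock that advances
whenever a trie node is entered or left. Let $in(L)$ and $out(L)$ be the positive
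times at which the label of $L$ is entered and left. Letters get {\em time} 0. The
entry item of $\lambda$ gets time $in(L')$ and its exit item gets time $out(L')$.
Each item is then defined from items with smaller times:
\begin{itemize}
\item $S_\lambda$ consists of letters, entry items of $L$, and later exit items of
$L$. The entry items have time $in(L)<in(L')$. A later exit item leads to a line
$L''$ whose label is smaller than that of $L'$ and incomparable with it, so its time
is $out(L'')<in(L')$.
\item $P_\lambda$ consists of letters and of entry and exit items of $L'$. The entry
items have time $in(L')<out(L')$. The exit items lead to proper descendants of the
label of $L'$, so their times are also below $out(L')$.
\end{itemize}
The size of the trie and the number of items in a line are bounded by constants.
Thus every line expands to a string of constant length. From now on we identify a
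sequence of items with its expansion.

\begin{definition}
For $a\le b$, the {\em core} of $[a..b]$ on line $L$ is the string
$c_{L,a}\,\gamma_{L,a}\,c_{L,a+1}\ldots\gamma_{L,b-1}\,c_{L,b}$. Its {\em own letters}
are the $b-a+1$ positions displayed here outside the gaps.
\end{definition}

Take a demand $z_1\rightarrow\cdots\rightarrow z_n$ and a vector $\q$. Let
$L_i=L(z_i,\q)$, let $z_i$ stand for $[a_i..b_i]$, and let $\lambda_i$ be the link from
$L_i$ to $L_{i+1}$. Let $R_i$ be the items of $L_i$ that lie strictly between the
entry item of $\lambda_{i-1}$ and the exit item of $\lambda_i$. For $i=1$ we start at
the letter $c_{L_1,a_1}$, and for $i=n$ we stop at the letter $c_{L_n,b_n}$. Thus
$R_i$ consists of a suffix of a gap, the core of $[a_i..b_i]$ on $L_i$, and a prefix
of a gap. Abbreviating $\lambda_i$ to $i$ in subscripts, the {\em target} of this
demand and vector is
\begin{equation} \label{eq:target}
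R_1\;\langle_1\,P_1\,\#_1\,S_1\,\rangle_1\;R_2\;\langle_2\,P_2\,\#_2\,S_2\,\rangle_2\;
\ldots\;R_n.
\end{equation}
By construction, for $1\le i<n$,
\begin{equation} \label{eq:overlap}
R_i\,\langle_i\,P_i\,\#_i\,S_i\ \textrm{ is a suffix of } L_i,
\qquad
P_i\,\#_i\,S_i\,\rangle_i\,R_{i+1}\ \textrm{ is a prefix of } L_{i+1},
\end{equation}
and both consist of whole items of those lines.

The text $T$ is the concatenation of all the targets, each followed by a new
separator symbol. It has length $O(|\Sys|)$ and is built in polynomial time.

\subsection{Compressing the Text with a Cover}

We create a nonterminal for each exit and entry item, and for each nonempty
prefix and suffix, made of whole items, of each line and each gap. An item needs at
most 3 symbols. A prefix or suffix needs at most 2, as it extends a shorter one by
one item. This costs at most 11 symbols per item. There are at most $2m^d$ items per
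node and per arc of $\Sys$.

Now take a smallest cover of $\Sys$. On each line of each of its nodes, we generate
the cores of all the intervals of $\I$ by following a scheme of size $\rho m$. Each
step joins two cores with the gap between them, and so takes at most 3 symbols.
The total is $3\rho m^d\cdot\vc(\Sys)$.

In each target, some $z_i$ belongs to the cover, so $R_i$ takes at most 3 symbols.
By (\ref{eq:overlap}), the part before $R_i$ is a sequence of $i-1$ suffixes of
lines, each followed by a bracket. The part after $R_i$ is a sequence of $n-i$
prefixes of lines, each preceded by a bracket. The target and its separator thus
add at most $2n+2\le 4n$ symbols to the initial rule. This gives one direction of
the reduction.

\begin{lemma} \label{lem:upper}
It holds that $g(T)\le m^d\,(3\rho\cdot\vc(\Sys)+22|\Sys|)$.
\end{lemma}

\section{Recovering a Cover from a Grammar}

Fix any run-length grammar of size $N$ that generates $T$, and put it in binary
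form. Its nonterminals may begin and end anywhere. Moreover, a junction may fall
inside the cores of many lines, since lines are nested in the gaps of other lines.
The brackets will let us charge each rule to just one of them.

\subsection{Charging One Interval to Each Rule}

Every occurrence of $\langle_\lambda$ in $T$ starts an occurrence of
$\langle_\lambda P_\lambda\#_\lambda$, and every occurrence of $\rangle_\lambda$ ends an
occurrence of $\#_\lambda S_\lambda\rangle_\lambda$. We call that occurrence the
{\em scope} of the bracket. Its length depends only on the bracket. A bracket
inside an item has its scope inside that item.

\begin{definition}
Let $Q$ be a substring of $T$. A position of $Q$ is {\em exposed} in $Q$ if it lies in
the scope of no bracket of $Q$. An occurrence of a core in $Q$ is {\em visible} if all
its own letters are exposed in $Q$.
\end{definition}

These notions depend only on the string $Q$, not on where it occurs. Inside a
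visible occurrence, the exposed positions are exactly the own letters, because
every item in its gaps is the scope of a bracket of $Q$.

Consider a rule $X\rightarrow YY'$, and two occurrences of cores that are visible in
$\F(X)$ and primary. Both have as an own letter the last exposed position before the
junction. The letter at that position identifies the line and the alignment. Hence
the union of the two occurrences is also a visible primary occurrence of a core.

It follows that, if the rule has any such occurrence, it has one that contains all
the others. If this is the core of $[a..b]$ on $L$, we call $(L,[a..b])$ the
{\em yield} of the rule. Each rule has at most one yield.

We say that an interval is {\em obtained} on $L$ if it is a singleton, or if it forms
a yield with $L$ and is the disjoint union of two intervals obtained on $L$. The
obtained intervals of length at least 2 form a scheme.

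\subsection{Tracking Cores Through the Parse Tree}

We show that, for every target (\ref{eq:target}), some $[a_i..b_i]$ is obtained on
$L_i$. All the brackets and markers mentioned below are those displayed in
(\ref{eq:target}).

Walk up the parse tree of $T$ from the leaf $\#_i$ until reaching a node that contains
$\langle_i$ or $\rangle_i$. Each step extends the span on one side only, so that node
contains exactly one of them. We say that $\#_i$ {\em leans left} in the first case and
{\em leans right} in the second. Let $i$ be the first index whose marker leans right,
or $i=n$ if there is none. Then:
\begin{itemize}
\item[(a)] if $i<n$, every node containing $\langle_i$ and $\#_i$ also contains
$\rangle_i$;
\item[(b)] if $i>1$, every node containing $\#_{i-1}$ and $\rangle_{i-1}$ also contains
$\langle_{i-1}$.
\end{itemize}

Consider the own letters of the core of $[a_i..b_i]$ in $R_i$. They lie in no scope, so
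they are exposed in every substring of $T$ that contains them. Let $\nu$ be a node of
the parse tree that contains at least one of them, and let $I(\nu)=[a..b]$ be the
indices of those it contains. The core of $[a..b]$ on $L_i$ then has a visible
occurrence in the string of $\nu$.

This occurrence cannot be extended to a visible occurrence of the core of
$[a..b+1]$. There are three cases.
\begin{itemize}
\item If $b<b_i$, the new letter would be the next own letter in $R_i$, which is
outside $\nu$.
\item If $b=b_i$ and $i=n$, the next symbol of $T$ is a separator, which occurs in no
core.
\item If $b=b_i$ and $i<n$, then by (\ref{eq:overlap}) the new letter would lie in
$S_i$. Thus $\nu$ would contain $\langle_i$ and $\#_i$, and by (a) also $\rangle_i$.
The scope of $\rangle_i$ includes $S_i$, so the new letter would not be exposed.
\end{itemize}
Symmetrically, the occurrence cannot be extended to $[a-1..b]$. If $a=a_i$ and $i=1$,
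it is preceded by a separator or starts the text. If $a=a_i$ and $i>1$, the new letter
would lie in $P_{i-1}$, and by (b) it would not be exposed.

Now suppose both children of $\nu$ contain some of these own letters. Then the
occurrence is primary, and since it cannot be extended, the yield of the rule at
$\nu$ is $(L_i,I(\nu))$. Moreover, $I(\nu)$ is the disjoint union of the intervals of
the two children. If only one child contains such letters, it has the same interval
as $\nu$. By induction from the leaves, every $I(\nu)$ is obtained on $L_i$. At the
root this interval is $[a_i..b_i]$, as we wanted.

\subsection{Counting the Yields}
\label{sec:runs}

An ordinary rule with $k$ symbols gives at most $k-1$ yields. For a rule
$X\rightarrow Y^e$, we show that the rules $Y^j\rightarrow Y^{j-1}Y$ with $j\ge4$ all
have the same yield, or all have none. Let $p=|\F(Y)|$.

By the times of Section~\ref{sec:expand}, no item is nested in itself, so a bracket
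occurs only once in its scope. A bracket of $\F(Y)$ occurs twice in $T$ at distance
$p$. Its scope thus has length at most $p$.

Further, every core contains a symbol that occurs in it exactly once. If its gaps
are empty, any letter will do. Otherwise take the bracket of an item with the largest
time, since the items of a line are distinct and nested items have smaller times. A
core occurring in $\F(Y)^j$ is therefore shorter than $2p$.

Hence a primary occurrence of a core for $Y^j\rightarrow Y^{j-1}Y$ lies in the last
three copies of $\F(Y)$, and the last four copies determine whether it is visible.
This proves the claim. A run-length rule, of size 2, thus gives at most 3 distinct
yields, and the whole grammar has at most $2N$.

Let $\I_L$ be the set of intervals of $\I$ obtained on line $L$. For each $\q$, the
nodes $z$ with $I_{q_{j(z)}}\in\I_{L(z,\q)}$ form a cover of $\Sys$, by the previous
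subsection. Summing over $\q$ gives $\sum_L|\I_L|\ge m^d\cdot\vc(\Sys)$. Each line $L$
has at least $\cost(\I_L)$ yields, and there are at most $m^{d-1}|\Sys|$ lines. By
Lemma~\ref{lem:intervals},
\[
2N\;\ge\;\sum_L\big(\rho|\I_L|-2m\big)\;\ge\;m^d\,\big(\rho\cdot\vc(\Sys)-2|\Sys|\big).
\]
This is the other direction of the reduction.

\begin{lemma} \label{lem:lower}
It holds that $\grl(T)\ge m^d\,(\rho\cdot\vc(\Sys)-2|\Sys|)/2$.
\end{lemma}

\section{Reducing the Alphabet}

Let the terminals of $T$ be $1,\ldots,\sigma$, and let $T'$ be the binary text obtained
by writing each terminal $i$ as $\mathtt{a}^i\mathtt{b}$. Bannai et
al.~\cite{BHHIJLR21} used this encoding to transfer approximation ratios for ordinary
grammars. We check that it also works with run-length rules.

All the codewords can be generated with $4\sigma$ symbols, and $\sigma\le g(T)$. Thus
$g(T')\le 5g(T)$.

Conversely, take a run-length grammar of size $N$ for $T'$ and split its ordinary rules
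into binary ones. For each symbol $X$ whose expansion contains a $\mathtt{b}$, we define
a symbol $\hat X$ that generates the decoding of the part after its first $\mathtt{b}$
and up to its last one. This part may be empty, and empty symbols are omitted.
\begin{itemize}
\item For $X\rightarrow YZ$ with a $\mathtt{b}$ on both sides, we use
$\hat X\rightarrow\hat Y\,i\,\hat Z$, where $i$ is the terminal whose codeword ends at
the first $\mathtt{b}$ of $\F(Z)$.
\item If only one side has a $\mathtt{b}$, we reuse the symbol of that side.
\item For $X\rightarrow Y^e$ we generate $(\hat Y\,i)^{e-1}\hat Y$, with $i$ defined in
the same way, using size at most 6.
\end{itemize}
Prepending $T[1]$ to the new initial symbol gives a run-length grammar for $T$ of size
at most $3N+2\le 5N$. Thus $\grl(T)\le 5\grl(T')$.

We now combine the bounds. Since $|\Sys|\le B\cdot\vc(\Sys)$ and $\rho\ge 22B$,
Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
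\[
\rho m^d\cdot\vc(\Sys)/4\;\le\;\grl(T)\;\le\;g(T)\;\le\;4\rho m^d\cdot\vc(\Sys).
\]
Let $\Lambda=\rho m^dM$, an integer that depends only on $r$ and $\Delta$. With
Lemma~\ref{lem:system} and the binary encoding, we obtain
\[
\Lambda\cdot\vc(H)/80\;\le\;\grl(T')\;\le\;g(T')\;\le\;20\Lambda\cdot\vc(H).
\]
Apply Lemma~\ref{lem:hyper} with gap $1600C$. If $\vc(H)\le K$, then
$g(T')\le 20\Lambda K$. If $\vc(H)>1600CK$, then $\grl(T')>C\cdot 20\Lambda K$. This
completes the proof of Theorem~\ref{thm:main}.

\section{Conclusions}

We have shown that the smallest grammar problem is not in APX unless
$\mathrm{P}=\mathrm{NP}$, with or without run-length rules, and already on binary texts.
The same holds for every size measure within a constant factor of $g(T)$. An example is
the least number of concatenations needed to assemble $T$ from single symbols, known as
the length of a shortest word chain or as the assembly index.

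Addition chains, the earlier evidence against good approximations, play no role in the
proof. The hardness comes from choosing where to cut overlapping strings. Our constants
are enormous, because the interval sets of Section~\ref{sec:intervals} grow like the
Ackermann function, and we claim no explicit rate at which the gap grows with $u$.

This leaves some natural questions. Is it NP-hard to achieve a ratio that grows at a
moderate rate, such as $\lg\lg\lg u$? Can the interval sets be replaced by a smaller
family of strings that are cheap when extended to either side but expensive alone? Does
the same hardness hold for the smallest collage system, where truncating a nonterminal is
a single operation and our lower bound no longer applies?

\end{document}
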